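\documentclass[a4paper,11pt,twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\disc}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Compact minimal surfaces in the homogeneous three-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
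\subjclass[2020]{Primary 53C42; Secondary 53A10, 53C30}
\keywords{Minimal surfaces, homogeneous 3-manifolds, left-invariant metrics, degree theory}

\begin{document}

\begin{abstract}
We prove that every homogeneous Riemannian $3$-sphere, whatever its curvature, contains compact embedded minimal surfaces of every genus. We also construct in each of these spheres compact non-orientable minimal surfaces, not multiply covered, of every Euler characteristic other than $1$ and $-1$. The value $1$ cannot occur. The value $-1$ is left open outside the Berger family.
\end{abstract}

\maketitle

\section{Introduction}

The topological types of the compact minimal surfaces of the round $3$-sphere have been known since the work of Lawson~\cite{L}. All orientable surfaces occur, even as embedded surfaces, and the only non-orientable surface that does not occur is the projective plane. His examples are obtained by spanning a geodesic polygon with a least area disc and reflecting the disc across its edges.

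After the round metric, the natural ones to consider are the homogeneous metrics, that is, the left-invariant metrics of $\mathrm{SU}(2)$. They depend on three parameters. Torralbo~\cite{T} extended Lawson's theorem to the two-parameter subfamily of Berger spheres. For the whole family, Meeks, Mira, P\'erez and Ros~\cite{MMPR} classified the minimal spheres. More recently Chu~\cite{C} proved by min-max methods that a $3$-sphere of positive Ricci curvature contains embedded minimal surfaces of every genus; he reports that Ketover obtained results of this kind independently. A left-invariant metric has positive Ricci curvature only when its three eigenvalues satisfy the strict triangle inequalities (cf.\ \cite{Mi}). So these results leave out an open set of homogeneous metrics in the orientable case, and all the non-Berger ones in the non-orientable case.

In this paper we treat all the homogeneous $3$-spheres. The difficulty is that, outside the Berger family, \emph{every non-trivial isometry with a fixed point is a half-turn}, so the polygons of small angle used in~\cite{L,T} are not available. Call an immersion \emph{primitive} if it does not factor through a covering of degree greater than one. Our main result (Theorems~\ref{tm:orientable} and~\ref{tm:non-orientable}, Corollary~\ref{cor:main}) is the following.
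\begin{quote}\itshape
In any homogeneous $3$-sphere, every compact orientable surface can be minimally embedded, and every compact non-orientable surface of Euler characteristic different from $\pm1$ admits a primitive minimal immersion.
\end{quote}
The projective plane never admits a minimal immersion. This is one surface short of a complete classification: we have not been able to decide the case of the connected sum of three projective planes when the metric is not a Berger one (Remark~\ref{rm:open}).

Section~\ref{sec:prelim} introduces the homogeneous spheres and a larger class of metrics, defined without curvature conditions, for which the orientable part holds. That class contains, up to isometry, all the metrics with minimal equators of Ambrozio, Marques and Neves~\cite{AMN} (Corollary~\ref{cor:equators}). Section~\ref{sec:hemisphere} proves an area bound and a compactness theorem for minimal surfaces in a hemisphere. The usual isoperimetric inequality is not available there, because the boundary of the hemisphere is itself minimal. We replace it by an argument with conformal test functions in the spirit of Korevaar~\cite{K} and Grigor'yan, Netrusov and Yau~\cite{GNY}. In Section~\ref{sec:orientable} we count modulo $2$ the minimal surfaces bounded by two crossing great circles. The idea of rounding the crossings in different ways and comparing the counts is due to Hoffman and White~\cite{HW} and to Hoffman, Traizet and White~\cite{HTW}, who used it to construct helicoids with handles.

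Finally, Section~\ref{sec:non-orientable} constructs the non-orientable surfaces by Lawson's reflection method, using right-angled polygons only. Most of these polygons have a double point, and a cut and paste argument like that of Osserman~\cite{O} shows that the Plateau solution does not pinch there.

\section{Preliminaries}\label{sec:prelim}

Let $\Sp^3$ be the group of unit quaternions $q=x_0+x_1\qi+x_2\qj+x_3\qk$. Write $(\mathbf e_1,\mathbf e_2,\mathbf e_3)=(\qi,\qj,\qk)$ and $E_a(q)=q\,\mathbf e_a$. Every homogeneous $3$-sphere is isometric to $\Sp^3$ with a left-invariant metric for which $E_1,E_2,E_3$ are orthogonal, say with $\abs{E_a}^2=1/\lambda_a$ (cf.\ \cite{Mi,MMPR}). The Berger spheres are those with two equal $\lambda_a$. The left translations $L_p$ are isometries, and so are the elements of
\[
D=\{\mathrm{id},r_1,r_2,r_3\},\qquad r_a(q)=\mathbf e_a\,q\,\mathbf e_a^{-1}.
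\]
The map $r_a$ is the half-turn about the great circle $C_a=\{\cos t+\mathbf e_a\sin t\}$, and $r_1r_2r_3=\mathrm{id}$. A minimal surface with a boundary arc on a left translate of some $C_a$ is continued across that arc by the corresponding half-turn.

An \emph{equator} is the zero set in $\Sp^3$ of a non-zero linear function $\ell$ of $\R^4$. Equators are known to be minimal for left-invariant metrics \cite{AMN,A}. We need slightly more.

\begin{lemma}\label{lm:levels}
For a left-invariant metric and a linear function $\ell$, on the set where $\nabla\ell\neq0$ we have
\begin{equation}\label{eq:levels}
\dv\frac{\nabla\ell}{\abs{\nabla\ell}}=-\mu\,\ell,\qquad\text{with $\mu$ smooth and positive.}
\end{equation}
Hence the equators are minimal and the caps $\{\ell\geq t\}$, $0<t<\max\ell$, are strictly mean convex.
\end{lemma}

\begin{proof}
The fields $E_a$ are divergence free, and $(E_aE_b+E_bE_a)\ell=-2\delta_{ab}\ell$. With $\ell_a=E_a\ell$ we have $\nabla\ell=\sum\lambda_a\ell_aE_a$, and we get~\eqref{eq:levels} with $\mu=\abs{\nabla\ell}^{-3}\sum_{a\neq b}\lambda_a\lambda_b\ell_b^2$.
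\end{proof}

If the equator $\{\ell=0\}$ is minimal, the trace of $\operatorname{Hess}\ell$ over its tangent planes vanishes. So, for a conformal harmonic map $f$, we have $\abs{\Delta(\ell\circ f)}\leq C(\abs{\ell\circ f}+\abs{\nabla(\ell\circ f)})$ near the zeros of $\ell\circ f$. By Hartman and Wintner~\cite{HaW}, either $\ell\circ f\equiv0$ or
\begin{equation}\label{eq:HW}
\parbox{0.8\textwidth}{\itshape at each zero of $\ell\circ f$, its leading term is a non-zero homogeneous harmonic polynomial.}
\end{equation}

We fix the notation
\[
u=x_1,\qquad S=\{u=0\},\qquad H=\{u\geq0\},\qquad \Gamma=C_2\cup C_3=\{x_1=x_2x_3=0\}.
\]
The two circles of $\Gamma$ cross at the \emph{vertices} $\pm1$ and divide $S$ into four \emph{lunes}. The half-turn $r_1$ preserves $H$, while $r_2$ and $r_3$ exchange it with the opposite hemisphere.

\begin{definition}
A smooth metric on $\Sp^3$ is \emph{admissible} if it is $D$-invariant and
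\begin{enumerate}[(i)]
\item equation~\eqref{eq:levels} holds for $\ell=u$ on $H\setminus\{\qi\}$;
\item the four lunes of the minimal sphere $S$ are strictly stable.
\end{enumerate}
\end{definition}

Left-invariant metrics are admissible. Indeed, turning $S$ about $C_3$ through equators gives a Jacobi field that vanishes exactly on $C_3$, and each lune is a proper part of one of its nodal domains. If $g$ is admissible, so is any $D$-invariant metric that is smoothly close to $g$ and equal to $g$ near $S$; near $\qi$ this is because $\operatorname{Hess}u$ is negative definite. By (i) and the maximum principle, the open hemisphere $\{u>0\}$ contains no closed minimal surface.

\section{Minimal surfaces in a hemisphere}\label{sec:hemisphere}

In this section $g$ is an admissible metric, and the constants are uniform along any sequence of admissible metrics $g_n$ converging smoothly to $g$.

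\subsection{An area bound}

\begin{lemma}\label{lm:poincare}
Given $t\in(0,1)$, there are a constant $C$ and a continuous function $\omega\geq0$ on $H$, positive on $\{u<t\}$, such that
\[
\int_M\omega\,\varphi^2\leq C\int_M\abs{\nabla\varphi}^2
\]
for every minimal surface $M\subset\{u>0\}$ and every $\varphi\in H^1_0(M)$.
\end{lemma}

\begin{proof}
On $\{0\leq u\leq t\}$ put $h=1/\abs{\nabla u}$, $\nu=h\nabla u$ and $Y=h\nu$. Write the unit normal of $M$ as $N=\langle N,\nu\rangle\nu+N'$ and let $a=\abs{N'}$. The field $\nabla_\nu\nu$ is the part of $-\nabla h/h$ orthogonal to $\nu$. Therefore the terms linear in $N'$ cancel in $\dv_MY=\dv Y-\langle\nabla_NY,N\rangle$, and
\[
\dv_MY=h\dv\nu+a^2\,\nu(h)-h\langle\nabla_{N'}\nu,N'\rangle\leq-cu+Ka^2
\]
for some $c,K>0$, by (i). Moreover $\langle Y,\nabla^Mu\rangle=a^2$, and the part of $Y$ tangent to $M$ has length at most $C_0a$. The function $\psi(u)=e^{-Ku}(t-u)_+^2/u$ satisfies $\psi'\leq-(K+1/u)\psi$, so
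\[
\dv_M(\psi Y)\leq-c\,u\psi-a^2\psi/u .
\]
For compactly supported $\varphi$, the first variation formula applied to $\varphi^2\psi Y$ gives
\[
\int\varphi^2\Bigl(c\,u\psi+\frac{a^2\psi}{u}\Bigr)\leq2C_0\int\abs{\varphi}\abs{\nabla\varphi}\,a\psi
\leq\int\varphi^2\frac{a^2\psi}{u}+C_0^2\int u\psi\,\abs{\nabla\varphi}^2 .
\]
Take $\omega=u\psi$, which is at most $1$.
\end{proof}

We will use two known results. The first is due to Ahlfors~\cite{Ah}: a compact Riemann surface of genus $\gamma$ with $b\geq1$ boundary components has a proper holomorphic map onto the closed unit disc of degree at most $2\gamma+b$. The second is the planar case of \cite[Theorem 1.1]{GNY}. For an annulus $A=\{r\leq\abs{z-z_0}<R\}$, $r\geq0$, let $2A=\{r/2\leq\abs{z-z_0}<2R\}$. Given a finite non-atomic measure on the plane and $k\geq1$, there are $k$ annuli $A$, each carrying a fraction at least $c/k$ of the mass, such that the annuli $2A$ are disjoint. Here $c>0$ is an absolute constant.

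\begin{proposition}\label{prop:area}
Let $M_n\subset H$ be compact orientable $g_n$-minimal surfaces with piecewise smooth boundary and with interior in $\{u>0\}$. If their genus, their number of boundary components and their boundary length are bounded, then so is their area.
\end{proposition}

\begin{proof}
We may assume that $M_n$ is connected. Suppose that the areas $\abs{M_n}$ tend to infinity. Push the area measure forward by an Ahlfors map, of degree at most $d$, and take $k_n=\lceil\abs{M_n}^{1/2}\rceil$ annuli as above. For one of them, $A_n$, the preimage of $2A_n$ meets $\partial M_n$ in a set of length at most $C/k_n$. This set has at most $2d$ components, since an annulus meets the unit circle in at most two arcs. After passing to a subsequence, it shrinks to a finite set $Z\subset H$.

Let $f_n:M_n\to[0,1]$ be the pull-back of the standard cut-off function equal to $1$ on $A_n$ and to $0$ outside $2A_n$. By conformal invariance,
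\[
\int\abs{\nabla f_n}^2\leq C,\qquad m_n:=\int f_n^2\geq c\abs{M_n}/k_n\to\infty .
\]
Let $V_n$ be the varifold of $M_n$ with weight $f_n^2/m_n$. It has mass $1$, and
\[
\abs{\delta V_n(X)}\leq\frac{\sup\abs X}{m_n}\Bigl(2\int f_n\abs{\nabla f_n}+\operatorname{length}(\partial M_n)\Bigr)\to0 .
\]
So a subsequence converges to a stationary varifold of $(\Sp^3,g)$, whose weight $\norm V$ is a probability measure on $H$. The monotonicity formula gives $\norm V(B_r)\leq Cr^2$ for all balls.

If $\xi$ is a smooth function on $\Sp^3$ vanishing near $Z$, then $\xi f_n$ vanishes on $\partial M_n$ for large $n$. Apply Lemma~\ref{lm:poincare} to it, divide by $m_n$ and pass to the limit:
\[
\int\omega\,\xi^2\,d\norm V\leq2C\int\abs{\nabla\xi}^2\,d\norm V .
\]
Logarithmic cut-offs around $Z$ make the right-hand side tend to $0$. Thus $\norm V(\{u<t\})=0$ for every $t<1$. Then $\norm V$ is concentrated at the point $\qi$, which contradicts $\norm V(B_r)\leq Cr^2$.
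\end{proof}

\subsection{Surfaces bounded by $\Gamma$ and by its roundings}

Let $\M(g)$ consist of the following surfaces $M$, each of which lies in a closed minimal surface $\Sigma$:
\begin{itemize}
\item the two \emph{trivial} surfaces $S\cap\{x_2x_3>0\}$ and $S\cap\{x_2x_3<0\}$, with $\Sigma=S$;
\item the surfaces $\Sigma\cap\{u>0\}$, where $\Sigma$ is a closed, embedded, $D$-invariant minimal surface with $\Sigma\cap S=\Gamma$.
\end{itemize}
Every component of $\Sigma$ meets $S$, so $\Sigma$ is connected. In the second case \eqref{eq:HW} shows that $\Sigma$ is transverse to $S$ along $\Gamma\setminus\{\pm1\}$, and that near each vertex it is a graph $x_1=\kappa x_2x_3+O(\abs x^3)$ with $\kappa\neq0$. So in all cases $M$ is, near each vertex, a graph over the two quadrants $\{\pm x_2x_3>0\}$ for one choice of sign. Let $s=(s_+,s_-)$ be these \emph{signs} at $1$ and $-1$.

The surface $M$ has at most two boundary cycles, so $\chi(M)\leq2$. Since $\chi(\Gamma)=-2$, we have $\chi(\Sigma)=2\chi(M)-2$. In other words,
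\begin{equation}\label{eq:genus}
\operatorname{genus}(\Sigma)=2-\chi(M).
\end{equation}
Put $\M_k(g)=\{M\in\M(g):\chi(M)\geq2-k\}$.

Now fix a pair of signs $\sigma=(\sigma_+,\sigma_-)$ and a smooth function $\vartheta$ on $[-1,1]$ equal to $\sigma_\pm$ near $\pm1$. For small $\eps>0$ define
\[
H_\eps=\{u\geq\eps\},\qquad\Gamma_\eps=\{x_1=\eps,\ x_2x_3=\eps\,\vartheta(x_0)\}\subset\partial H_\eps .
\]
The \emph{rounding} $\Gamma_\eps$ is a smooth $r_1$-invariant curve, with length and total curvature bounded independently of $\eps$. It has two components if $\sigma_+=\sigma_-$, and one otherwise.

Given $M\in\M(g)$, choose an $r_1$-invariant vector field transverse to $\Sigma$ and equal to $\pm\partial/\partial x_1$ near the vertices, in the coordinates $(x_1,x_2,x_3)$. Its flow defines graphs over $\Sigma$. The projection of $\Gamma_\eps$ to $\Sigma$ bounds a domain $\Omega_\eps$ that tends to $M$ as $\eps\to0$. Near $\pm1$ this domain is $\{s_\pm(x_2x_3-\sigma_\pm\eps)>0\}$. If $s_\pm=\sigma_\pm$ the two corners of $M$ are rounded off, and otherwise they are joined by a band. Hence
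\begin{equation}\label{eq:euler}
\chi(\Omega_\eps)=\chi(M)-d(s,\sigma),
\end{equation}
where $d(s,\sigma)\in\{0,1,2\}$ is the number of entries in which $s$ and $\sigma$ differ.

Let $\rho=(\operatorname{dist}(\cdot,\{\pm1\})^2+\eps)^{1/2}$. In the metric $\rho^{-2}g$ the domains $\Omega_\eps$ have uniformly bounded geometry, boundary included. Using H\"older norms in this metric, we set
\[
\norm v=\norm{v/\rho}_{C^{2,1/2}(\Omega_\eps)},\qquad\norm v'=\norm{\rho v}_{C^{0,1/2}(\Omega_\eps)} .
\]
By $D$-invariance, $g$ is diagonal at the vertices in the coordinates $(x_1,x_2,x_3)$. In blow-up arguments we tacitly multiply each coordinate by a constant to make it Euclidean there. This changes $\Gamma_\eps$ only by constants.

\subsection{Compactness}

\begin{proposition}\label{prop:compact}
Fix $k\geq0$.
\begin{enumerate}[(a)]
\item If $M_n\in\M_k(g_n)$, then a subsequence of the closed surfaces $\Sigma_n$ converges smoothly, with multiplicity one, to the closed surface $\Sigma$ of some $M\in\M_k(g)$.
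\item Let $\eps_n\to0$, and let $M_n\subset H_{\eps_n}$ be compact, embedded, $r_1$-invariant $g$-minimal surfaces with $\partial M_n=\Gamma_{\eps_n}$ and $\chi(M_n)\geq2-k$. Then there is $M\in\M_k(g)$ such that, along a subsequence, $M_n$ is the graph of a function $v_n$ on $\Omega_{\eps_n}$ with $\norm{v_n}\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (a) we may assume that the $M_n$ are not trivial, and we put $\eps_n=0$. The areas are bounded by Proposition~\ref{prop:area}. The integrals of the squared norms of the second fundamental forms are then bounded by the Gauss--Bonnet theorem. By the curvature estimates in the interior and at the boundary \cite{CS,W87}, there is a finite $D$-invariant set $F\ni\pm1$ away from which a subsequence converges smoothly, sheet by sheet. The limit is a proper minimal immersion of a surface $\widetilde M$ into $H\setminus F$. Its sheets may coincide but do not cross. Along $\Gamma\setminus F$ exactly one of them ends; we call it the \emph{half-sheet}.

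\emph{Step 1: every component of $\widetilde M$ has boundary.} A component $M'$ without boundary has finite area, hence quadratic area growth at the points of $F$ by monotonicity. Let $\xi$ be a logarithmic cut-off around $F$. Apply Lemma~\ref{lm:poincare} to $\xi$ on the part of $M_n$ that converges to $M'$, and pass to the limit. This gives $\int_{M'}\omega=0$ for every $t<1$, which is absurd.

\emph{Step 2: the multiplicity is one.} Suppose first that no component of $\widetilde M$ lies in $S$. By the maximum principle, the interior of $\widetilde M$ lies in $\{u>0\}$, and the set of interior points where two sheets coincide is open and closed. If it is not empty, it reaches $\Gamma$ by Step 1. Both sheets must then end there, which is impossible. So $\widetilde M$ is embedded.

Suppose now that some component lies in $S$. By $r_1$-invariance, opposite lunes are covered by the same number of sheets; call these numbers $m_+$ and $m_-$. By Step 1 the half-sheet lies in $S$ along some edge of $\Gamma$, so $\abs{m_+-m_-}=1$. Then it lies in $S$ along all four edges, and so all of $\widetilde M$ lies in $S$. In $M_n$ the sheets are disjoint and ordered by the height $u$. Near $\Gamma$ the half-sheet is the lowest one, because $u$ attains its minimum $\eps_n$ on $\partial M_n$. If $m_+,m_-\geq1$, the highest sheets would form a component without boundary, against Step 1. Hence $\{m_+,m_-\}=\{0,1\}$ and the limit is a trivial surface.

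\emph{Step 3: regularity.} If the limit is not trivial, then $\widetilde M\cup r_2(\widetilde M)$ is an embedded minimal surface of $\Sp^3\setminus F$ with finite area and finite total curvature. Its singularities are removable \cite[Proposition 1]{CS}, so its closure $\Sigma$ is smooth and embedded. By the maximum principle $\Sigma\cap S=\Gamma$. So in both cases the limit is some $M\in\M(g)$. In case (a), $\Sigma_n\to\Sigma$ with multiplicity one, and Allard's theorem~\cite{Al1} makes the convergence smooth. This proves (a). In case (b), Allard's interior and boundary theorems \cite{Al1,Al2} give smooth convergence away from $\pm1$.

\emph{Step 4: the vertices in case \textup{(b)}.} We work at one vertex, with signs $s$ and $\sigma$, and use coordinate balls $B_r$. Fix a small $\eta>0$. Call a radius $r$ \emph{good} for $M_n$ if, after dilation by $1/r$, the part of $M_n$ in $B_{2r}\setminus B_r$ is $\eta$-close in $C^2$ to the corresponding part of the flat domain $\{x_1=0,\ s(x_2x_3-\sigma\eps_n)>0\}$. Since $M$ is tangent to $S$ at the vertex, there is $\delta>0$ such that the radii in any compact subset of $(0,\delta]$ are good for large $n$. Let $\tau_n$ be the least number $\geq3\sqrt{\eps_n}$ such that all the radii in $(\tau_n,\delta]$ are good. Then $\tau_n\to0$.

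Dilate by $1/\tau_n$. The first variation formula for the position vector bounds the area in each ball. So a subsequence converges to a varifold $V$ in the half-space $\{x_1\geq0\}$ of $\R^3$, stationary away from the curve $\{x_1=0,\ x_2x_3=a\}$, where $a=\lim\sigma\eps_n/\tau_n^2$. Outside a ball, $V$ is the graph of a function $h\geq0$ over the two ends of $\{s(x_2x_3-a)>0\}$. This function vanishes on the curve and has $\abs{\nabla h}\leq C\eta$.

In polar coordinates $(r,\phi)$ adapted to an end, that end lies in the sector $\abs\phi\leq\pi/4+\pi/50$ for large $r$. There the functions $b_\pm=r^{\pm3/2}\cos(7\phi/4)$ are positive and satisfy $\Delta b_\pm=-\frac{13}{16}r^{-2}b_\pm$. For small $\eta$ they are supersolutions of the linear equation $a^{ij}(\nabla h)\,\partial_{ij}h=0$ satisfied by $h$. As $h=O(r)$, the maximum principle gives $h\leq Cb_-+\epsilon b_+$ for every $\epsilon>0$. So $h\to0$ at infinity.

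By the convex hull property, $V$ is supported in the plane $\{x_1=0\}$. Each component of the complement of the curve in this plane is unbounded. By the constancy theorem, $V$ is the domain $\{s(x_2x_3-a)>0\}$ with multiplicity one. Allard's theorems now give smooth convergence, except at the origin if $a=0$. In particular, radii slightly smaller than $\tau_n$ are good, which forces $\tau_n=3\sqrt{\eps_n}$ for large $n$. Then $a\neq0$ and the convergence is smooth in $B_1$ too.

Since $\eta$ is arbitrary, $M_n$ is a graph over $\Omega_{\eps_n}$, and $v_n/\rho\to0$ in $C^2$ for the metric $\rho^{-2}g$. Schauder estimates give $\norm{v_n}\to0$. Finally $M\in\M_k(g)$ by~\eqref{eq:euler}.
\end{proof}

\section{Compact embedded minimal surfaces with arbitrary genus}\label{sec:orientable}

By~\eqref{eq:genus}, we have to show that every Euler characteristic $\chi\leq2$ occurs in $\M(g)$. We will count the elements of $\M(g)$ by comparing them with the surfaces bounded by the four types of roundings.

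\subsection{Perturbing the metric}

We say that $M\in\M(g)$ is \emph{nondegenerate} if it has no non-zero bounded $r_1$-invariant Jacobi field vanishing on $\Gamma\setminus\{\pm1\}$. By reflection and removal of isolated singularities, this is equivalent to the absence of non-zero $D$-invariant normal Jacobi fields on $\Sigma$. The trivial surfaces are nondegenerate by (ii). The next lemma is a version of White's bumpy metric theorem~\cite{W91}.

\begin{lemma}\label{lm:bumpy}
Given an admissible metric $g$ and $k\geq0$, there are admissible metrics $g'$ arbitrarily close to $g$ such that $\M_k(g')$ is finite and its elements are nondegenerate.
\end{lemma}

\begin{proof}
Let $\Sigma\neq S$ come from $\M_k(g)$, and let $J\neq0$ be a $D$-invariant normal Jacobi field on it. By unique continuation, $J$ is non-zero at some point of $\Sigma\setminus S$ with trivial stabilizer. So there is a $D$-invariant function $f$, supported in $\Sp^3\setminus S$, with $\int_\Sigma df(J)\neq0$. By Proposition~\ref{prop:compact}(a), finitely many such functions $f_1,\dots,f_m$ are enough to detect all the pairs $(\Sigma,J)$.

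For small $y\in\R^m$ the metric $g_y=\exp(2\sum y_if_i)\,g$ is admissible. The derivative of the mean curvature vector of $\Sigma$ with respect to $y_i$ is $-2(\nabla f_i)^\perp$. Hence the mean curvature, as a function of $y$ and of the $D$-invariant normal graphs over $\Sigma$, has surjective differential at $(0,\Sigma)$. Its zero set is locally an $m$-manifold, and the critical points of the projection to $y$ are the surfaces that carry invariant Jacobi fields. By Proposition~\ref{prop:compact}(a), finitely many of these local manifolds contain all of $\M_k(g_y)$ for small $y$. Sard's theorem gives arbitrarily small $y$ for which all these surfaces are nondegenerate. They are then isolated, and so finite in number.
\end{proof}

\subsection{Rounding the boundary}

\begin{proposition}\label{prop:rounding}
Let $M\in\M(g)$ be nondegenerate and fix $\sigma$. There is $\delta>0$ such that, for all small $\eps$, there is exactly one $r_1$-invariant function $v$ on $\Omega_\eps$ with $\norm v\leq\delta$ whose graph $M_\eps$ is minimal with boundary $\Gamma_\eps$. This surface lies in $H_\eps$, tends to $M$ as $\eps\to0$, and has no non-zero $r_1$-invariant Jacobi field vanishing on its boundary.
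\end{proposition}

\begin{proof}
All the functions in this proof are $r_1$-invariant. Write the mean curvature of the graph of $v$ as $Lv+Q(v)$, where $L$ is its linearization at $0$. The operator is quasilinear, so for small $v_1,v_2$ we have, uniformly in $\eps$,
\begin{equation}\label{eq:Q}
\norm{Q(v_1)-Q(v_2)}'\leq C(\norm{v_1}+\norm{v_2})\norm{v_1-v_2}.
\end{equation}
The height of $\Gamma_\eps$ over $\Sigma$ extends to a function $b_\eps$ whose ordinary $C^3$ norm is $O(\eps)$. Indeed, near a vertex $\Sigma$ is a graph $x_1=x_2x_3\,\kappa(x_2,x_3)$ with $\kappa$ smooth, and the height is $\pm\eps(1-\sigma_\pm\kappa)$. Thus $\norm{b_\eps}=O(\sqrt\eps)$.

We claim that, for small $\eps$ and with $C$ independent of $\eps$,
\begin{equation}\label{eq:linear}
\norm v\leq C\norm{Lv}'\qquad\text{whenever } v|_{\partial\Omega_\eps}=0 .
\end{equation}
If not, the Schauder estimates in the metric $\rho^{-2}g$ provide $\eps_n\to0$, functions $v_n$ and points $p_n$ with
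\[
\sup\abs{v_n}/\rho=\abs{v_n(p_n)}/\rho(p_n)=1,\qquad\norm{Lv_n}'\to0 .
\]
If $\rho(p_n)$ stays away from $0$, the limit is a non-zero bounded invariant Jacobi field on $M$ vanishing on $\Gamma$. This contradicts nondegeneracy. If $\rho(p_n)\to0$, dilate the domain and the function by $1/\rho(p_n)$. The limit is a non-zero harmonic function of $\zeta=x_2+ix_3$ on a domain $\{\pm(x_2x_3-a)>0\}$. It vanishes on the boundary and is $O(1+\abs\zeta)$. It is even, by $r_1$-invariance. So it is a harmonic function of $\zeta^2$ on a half-plane, with zero boundary values and sublinear growth. Such a function vanishes, and the claim is proved.

The Dirichlet problem for $L$ has index zero, so it is invertible by~\eqref{eq:linear}. With~\eqref{eq:Q}, the contraction principle gives a unique solution with $\norm v\leq\delta$, and it satisfies $\norm v=O(\sqrt\eps)$. The linearized operator at this solution is still invertible.

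It remains to see that $M_\eps\subset H_\eps$. If $M$ is trivial, let $U\subset S$ be a strictly stable neighborhood of $\overline M$, which exists by (ii). If $M$ is not trivial, let $U\subset S$ be the union of two small strictly stable discs about the vertices. In the second case $u\geq\eps$ on $M_\eps$ outside any fixed neighborhood of the vertices, for small $\eps$, because $M$ is transverse to $S$ along its edges. So in both cases the part of $M_\eps$ in $\{u<0\}$ lies over a fixed compact subset of $U$, at depth $o(1)$. The normal graphs over $U$ of the small multiples of the first eigenfunction, on the side $\{u<0\}$, have mean curvature pointing strictly towards $S$. By the maximum principle that part is empty. Then, by (i) and the maximum principle again, $u$ has no interior minimum smaller than $\eps$ on $M_\eps$.
\end{proof}

\subsection{Counting the surfaces}

We use the following special case of a theorem of Hoffman and White \cite[Theorem 2.7]{HW}.

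\begin{theorem*}
Let $N$ be a compact Riemannian $3$-ball with smooth strictly mean convex boundary that contains no closed minimal surface, and let $G$ be a group of isometries of $N$. Let $\Gamma'\subset\partial N$ be a smooth curve that bounds a $G$-invariant region of $\partial N$, and let $M_0$ be a compact surface with boundary diffeomorphic to $\Gamma'$. Consider the $G$-invariant embedded minimal surfaces in $N$ with boundary $\Gamma'$ that are diffeomorphic to $M_0$. Suppose that none of them has a non-zero $G$-invariant normal Jacobi field vanishing on $\Gamma'$. Then their number is odd if $M_0$ is a union of discs, and even otherwise.
\end{theorem*}

Suppose that $\M_k(g)$ is finite and that its elements are nondegenerate. For $\gamma\leq k$, let $a_\gamma(s)$ be the number of $M\in\M(g)$ with signs $s$ and $\chi(M)=2-\gamma$. It is zero for $\gamma<0$.

Fix $\sigma$ and a small $\eps$. By Propositions~\ref{prop:compact}(b) and~\ref{prop:rounding}, every $r_1$-invariant embedded minimal surface in $H_\eps$ with boundary $\Gamma_\eps$ and $\chi\geq2-k$ is $M_\eps$ for a unique $M\in\M_k(g)$. So the theorem applies with $N=H_\eps$, $G=\{\mathrm{id},r_1\}$ and the region $\{x_2x_3\geq\eps\vartheta(x_0)\}$ of $\partial H_\eps$. Add up over the finitely many types $M_0$ with $\chi(M_0)=2-\gamma$ and use~\eqref{eq:euler}. For $0\leq\gamma\leq k$ we obtain, modulo $2$,
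\begin{equation}\label{eq:count}
\sum_s a_{\gamma-d(s,\sigma)}(s)\equiv
\begin{cases}
1&\text{if $\gamma=0$ and $\sigma_+=\sigma_-$,}\\
1&\text{if $\gamma=1$ and $\sigma_+\neq\sigma_-$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
This determines the parity of $a_\gamma(\sigma)$ by induction on $\gamma$. The solution is, for $0\leq\gamma\leq k$,
\begin{equation}\label{eq:solution}
a_\gamma(s)\text{ is odd}\iff s_+s_-=(-1)^\gamma .
\end{equation}
Indeed, with these values the two terms of~\eqref{eq:count} with $d=1$ cancel each other, and the terms $s=\sigma$ and $s=-\sigma$ cancel when $\gamma\geq2$. For $\gamma=0,1$ only the term $s=\sigma$ remains, and it equals the right-hand side.

\begin{theorem}\label{tm:orientable}
Let $g$ be an admissible metric on $\Sp^3$, for instance any left-invariant one. For every $\gamma\geq0$ there is a compact embedded minimal surface of genus $\gamma$ in $(\Sp^3,g)$ that is $D$-invariant and contains $C_2\cup C_3$.
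\end{theorem}

\begin{proof}
Take metrics $g_n\to g$ as in Lemma~\ref{lm:bumpy}, with $k=\gamma$. By~\eqref{eq:solution} and~\eqref{eq:genus}, some element of $\M_\gamma(g_n)$ lies in a closed surface $\Sigma_n$ of genus $\gamma$. By Proposition~\ref{prop:compact}(a), a subsequence converges smoothly and with multiplicity one to the required surface.
\end{proof}

\begin{corollary}\label{cor:equators}
If all the equators are minimal for a metric $g$ on $\Sp^3$, then $(\Sp^3,g)$ contains compact embedded minimal surfaces of every genus.
\end{corollary}

\begin{proof}
By \cite{AMN} (see also~\cite{A}), these metrics correspond bijectively and $\mathrm{SL}(4,\R)$-equivariantly to the algebraic curvature tensors $R$ of $\R^4$ with positive sectional curvature. By Thorpe~\cite{Th}, $R+t\ast$ is a positive definite form on $\Lambda^2\R^4$ for some $t$. Here $\ast$ denotes the wedge pairing, which has signature $(3,3)$. Diagonalize the two forms simultaneously, and recall that $\mathrm{SL}(4,\R)$ maps onto $\mathrm{SO}_0(3,3)$. After a linear change of coordinates, $R$ is then diagonal in the standard basis of self-dual and anti-self-dual forms. The group $D$ acts on this basis by signs, so $g$ is $D$-invariant.

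Let $\bar g$ be the round metric and $T=\nabla-\overline\nabla$. Then $\operatorname{Hess}u=-u\bar g-du\circ T$. The trace of $du\circ T$ over $\ker du$ vanishes, because the equator tangent to that plane is minimal. This gives (i), and (ii) follows as in Section~\ref{sec:prelim}. So Theorem~\ref{tm:orientable} applies.
\end{proof}

\section{Non-orientable minimal surfaces}\label{sec:non-orientable}

In this section the metric is left-invariant. We write $q=z+w\qj$, with $z=x_0+\qi x_1$ and $w=x_2+\qi x_3$, so that $C_1=\{w=0\}$.

\subsection{The polygons}

For $n=0$ and for each $n\geq2$ we define a right-angled polygon $P_n$, a point $p\in C_1$ and a closed wedge $W\supset P_n$ bounded by two half-equators that meet along $C_1$.

For $n=0,2$ let $p=\qi$ and $W=\{x_2,x_3\geq0\}$. Join by quarter circles the successive points
\[
P_0:\ 1,\ \qi,\ -1,\ \qj,\ \qk,\ 1,\qquad\qquad
P_2:\ 1,\ \qi,\ -1,\ \qj,\ -\qi,\ \qk,\ 1 .
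\]
The point $\qi$ is not a corner, so $P_0$ is a quadrilateral and $P_2$ is a pentagon. Both are Jordan curves.

For $n\geq3$ let $\alpha=\pi/n$, $p=e^{\qi\alpha}$ and $W=C_1\cup\{\alpha-\pi/2\leq\arg w\leq\alpha\}$. The pentagon $P_n$ has successive corners $1,p,-p,p,-1$ and edges
\begin{gather*}
\beta_1=\{e^{\qi t}:0\leq t\leq\alpha\},\qquad
\beta_2=\{pe^{\qj t}:0\leq t\leq\pi\},\qquad
\beta_3=\{pe^{-\qk t}:0\leq t\leq\pi\},\\
\beta_4=\{e^{\qi t}:\alpha\leq t\leq\pi\},\qquad
\beta_5=\{e^{\qj t}:0\leq t\leq\pi\}.
\end{gather*}
On $\beta_2$, $\beta_3$ and $\beta_5$ the argument of $w$ equals $\alpha$, $\alpha-\pi/2$ and $0$, respectively. The only double point of $P_n$ is $p$.

In all cases the half-turns about the edges are isometries, and those about two consecutive edges are distinct and commute. We have $L_pr_aL_p^{-1}=L_{p^2}r_a$ for $a=2,3$, and $r_1$ commutes with $L_p$. Therefore the half-turns about the edges generate the group
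\[
G=\{L_{p^{2m}}\,r:\ m\in\mathbb Z,\ r\in D\},
\]
of order $8$ if $n=0$ and $4n$ if $n\geq2$. This group preserves $C_1$ and permutes the equators through $C_1$. The product of three of these half-turns is the identity: take $r_1,r_2,r_3$ if $n=0,2$, and the half-turns about $\beta_1,\beta_2,\beta_3$ if $n\geq3$.

\subsection{The Plateau solution}

\begin{lemma}\label{lm:plateau}
There is a continuous map $f:\overline\disc\to W$ of finite energy that is conformal and harmonic in the open disc $\disc$ and parametrizes $P_n$ monotonically on $\partial\disc$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the infimum of the areas of the Lipschitz discs in $W$ that span $P_n$. For $n\geq3$, the double point splits $P_n$ into two loops. They bound the lunes
\[
\Lambda_1=\{x_3=0,\ x_1\geq0,\ x_2\geq0\},\qquad\Lambda_2=W\cap\{z\in\R p\}.
\]
We first show that
\begin{equation}\label{eq:douglas}
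\mathcal A<\abs{\Lambda_1}+\abs{\Lambda_2}.
\end{equation}
Because $0<\alpha<\pi/2$, the lunes cross transversally along the arc $\{p\cos t+\qj\sin t:0\leq t\leq\pi/2\}$. Cut both of them along the half of this arc that starts at $p$. Each becomes a disc with two new boundary arcs. Glue the new arc next to $\beta_1$ to the one next to $\beta_2$, and the new arc next to $\beta_4$ to the one next to $\beta_3$. The result is a disc in $W$ that spans $P_n$ and has area $\abs{\Lambda_1}+\abs{\Lambda_2}$. It has creases in the interior of $W$, and smoothing a crease lowers the area. This proves~\eqref{eq:douglas}.

Let $\ell_0$ be a linear function that vanishes on $C_1$ and is positive on $W\setminus C_1$. Central projection identifies the open hemisphere $\{\ell_0>0\}$ with $\R^3$. There $W\setminus C_1$ is a slab and all the planes are minimal. Fix an interior point $o$ of $W$. The maps $\Psi_m(q)=(q+o/m)/\abs{q+o/m}$ tend smoothly to the identity and send $W$ into its interior. Perturb $\Psi_m(P_n)$ to a Jordan curve by a perturbation that tends to zero in the Lipschitz norm.

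Let $f_m$ be a conformal least area disc spanning this curve in a cap $\{\ell_0\geq t_m\}$, $t_m>0$, whose interior contains $\Psi_m(W)$. Such a disc exists and is harmonic because the cap is strictly mean convex (cf.\ \cite{MY}): extend the metric outside the cap to a cylindrical end of bounded geometry foliated by strictly mean convex spheres, and use Morrey's solution~\cite{Mo} and the maximum principle. Using planes as barriers, we see that $f_m$ takes values in $W$. Also $\limsup\operatorname{area}(f_m)\leq\mathcal A$. Normalize $f_m$ by a three-point condition.

Suppose that the monotone maps that reparametrize the boundary curves are not equicontinuous. The Courant--Lebesgue lemma then gives cross-cuts of $\disc$ whose images have length tending to $0$ and whose ends tend to two different parameters of $P_n$. This is possible only if $n\geq3$ and these are the two parameters of $p$. The cross-cuts then split $f_m$ into two discs whose boundaries tend uniformly, with bounded length, to $\partial\Lambda_1$ and $\partial\Lambda_2$.

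Each $\Lambda_i$ lies in the closure of a plane of $\R^3$. The unit normal field of the foliation by planes parallel to it is divergence free. The boundary of the $i$-th disc is joined to $\Psi_m(\partial\Lambda_i)$, in the open hemisphere, by an annulus of area $o(1)$. So the flux of that field through the $i$-th disc tends to $\pm\abs{\Lambda_i}$. This gives $\liminf\operatorname{area}(f_m)\geq\abs{\Lambda_1}+\abs{\Lambda_2}$, against~\eqref{eq:douglas}.

So the boundary values are equicontinuous. By the Courant--Lebesgue lemma, every point of $\overline\disc$ has a relative neighborhood of uniform size whose boundary is mapped by $f_m$ to a short loop. The image of this neighborhood has small area, by comparison with a cone inside the cap, and so it has small diameter by monotonicity. Hence the $f_m$ are equicontinuous on $\overline\disc$. A subsequence converges uniformly, and smoothly in $\disc$, to the required map.
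\end{proof}

\subsection{The closed surface}

The map $f$ is smooth up to the open edges~\cite{HH}, and it is not constant on any boundary arc. Glue the copies $\{\phi\}\times\overline\disc$, $\phi\in G$, identifying $\phi$ and $\phi r$ along each edge with half-turn $r$. We get a closed connected surface $\Sigma$ and a map $\Phi(\phi,x)=\phi(f(x))$. This map is conformal and harmonic across the edges, by reflection. It is also so at the corners, where four copies meet, by the removable singularity theorem~\cite{SU}. If $P_n$ has $m$ corners, then
\[
\chi(\Sigma)=\abs G\,(1-m/4)=-n .
\]
An orientation of $\Sigma$ would give a homomorphism $G\to\{\pm1\}$ equal to $-1$ on the half-turn about each edge. There is none, because three of these half-turns have trivial product. So $\Sigma$ is non-orientable.

Let $K\subset\Sigma$ be the $G$-orbit of the edges mapped into $C_1$; it is a union of disjoint smooth closed curves. Let $I$ be the orbit of the corner mapped to $-p$, with $I=\emptyset$ if $n=0$. Thus $\abs I=n$. By~\eqref{eq:HW}, the non-negative function $\ell_0\circ f$ has no zeros in $\disc$. So $\Phi^{-1}(C_1)=K\cup I$.

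\begin{lemma}\label{lm:branch}
The map $\Phi$ is an immersion.
\end{lemma}

\begin{proof}
Near each point of $\Sigma$ we have $\Phi=\operatorname{Re}(\mathbf a\,\zeta^m)+o(\abs\zeta^m)$ in normal coordinates, with $\mathbf a\neq0$ isotropic and $m\geq1$ (cf.\ \cite{HH}). The branch points are those with $m\geq2$. On an edge $m$ is odd, because the boundary parametrization is monotone. At a corner $m$ is odd too, because the two edges are orthogonal. One copy of the disc is therefore tangent to a planar sector of angle $m\pi$ at an edge point, and of angle $m\pi/2$ at a corner. The tangent cone of $W$ at a point of $C_1$ contains no planar sector of angle greater than $\pi$. So $m=1$ on $K\cup I$.

It follows that $w\circ\Phi$ vanishes exactly to first order along $K$. So the function $\Theta=\arg(w\circ\Phi)$, taken modulo $\pi$, extends smoothly to $\Sigma\setminus I$. At the points of $I$ the tangent plane is transverse to $C_1$, and so $\nabla\Theta$ has index $1$ there.

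Consider a critical point of $\Theta$ with value $\theta$, and let $\ell=\operatorname{Im}(e^{-\qi\theta}w)$. By~\eqref{eq:HW}, the leading term of $\ell\circ\Phi$ there is a harmonic polynomial, of some degree $d$. If the point is not on $K$, then $d\geq2$ and $\nabla\Theta$ has an isolated zero of index $1-d$. If it is on $K$, then up to a non-vanishing factor $\ell\circ\Phi$ is the product of $\Theta-\theta$ and a defining function of $K$. So $d\geq3$, the leading term of $\Theta-\theta$ is a product of $d-1$ distinct real linear factors, and the index is $2-d$. Thus all the critical points have negative index. By the Poincar\'e--Hopf theorem,
\begin{equation}\label{eq:index}
\sum_{\text{critical points of }\Theta}\abs{\operatorname{index}}=\abs I-\chi(\Sigma)=2n .
\end{equation}

A branch point is a critical point of $\Theta$ with $d\geq m$, so it contributes at least $m-1$ to this sum. This rules out branch points if $n=0$. Let $n\geq2$. The orbit of an interior branch point has $4n$ elements. The orbit of a branch point on an edge has $2n$ elements, with $m\geq3$. Both possibilities contradict~\eqref{eq:index}.

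The only corners outside $K\cup I$ are $\qj$ and $\qk$ for $n=2$. At each of them both edges lie in one equator through $C_1$, so both are critical points. Their orbits have four points in total. By~\eqref{eq:index} each of these has index $-1$, which excludes $m\geq3$.
\end{proof}

\begin{theorem}\label{tm:non-orientable}
For $n=0$ and for every $n\geq2$, the compact non-orientable surface of Euler characteristic $-n$ admits a primitive minimal immersion in every homogeneous $3$-sphere.
\end{theorem}

\begin{proof}
It only remains to check that the immersion is primitive. Let $n\geq2$ and $x\in I$. The map $\Phi$ is injective on $I$, whose image consists of the $n$ points $-p^{2m+1}$. So any other preimage of $\Phi(x)$ lies in $K$, where the tangent plane contains the direction of $C_1$. At $x$ it does not. Hence no other point has the same image and the same tangent plane as $x$, and $\Phi$ does not factor through a non-trivial covering.

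If $n=0$, factor $\Phi$ through a covering of the largest possible degree; the degrees are bounded because the areas of closed minimal surfaces are bounded below. The quotient is again a Klein bottle, and its immersion is primitive.
\end{proof}

Theorems~\ref{tm:orientable} and~\ref{tm:non-orientable} together give the main result.

\begin{corollary}\label{cor:main}
Let $X$ be a homogeneous $3$-sphere. Every compact surface of Euler characteristic different from $\pm1$ admits a primitive minimal immersion in $X$, which can be taken to be an embedding if the surface is orientable.
\end{corollary}

\begin{remark}\label{rm:open}
By~\cite{MMPR}, an immersed minimal sphere in $X$ is unique up to left translations, so it is an embedded equator. The double cover of an immersed minimal projective plane would be a non-injective minimal immersion of the sphere. So Euler characteristic $1$ never occurs. Euler characteristic $-1$ occurs in the Berger spheres~\cite{T}. For the other homogeneous spheres we have neither a construction nor an obstruction, and it is the only case left undecided.
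\end{remark}

\end{document}
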